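\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\Riem}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Mfd}{\mathsf{Mfd}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\inter}{\operatorname{int}}
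\newcommand{\tr}{\operatorname{tr}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\eps}{\epsilon}
\newcommand{\lra}{\longrightarrow}

\title[$E_\infty$-structures on spaces of psc metrics]{$E_\infty$-structures on spaces of\\ positive scalar curvature metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for $d\geq 5$ connected sum makes the whole space of positive scalar curvature metrics on $S^d$ into an $E_\infty$-space. Ebert and Randal-Williams had obtained an infinite loop structure on its invertible components for $d \geq 6$, without relating it to the little discs action. We also obtain $E_\infty$-structures for all simply connected closed psc manifolds of dimension at least $5$, and for many others.

We further prove that concordant psc metrics become isotopic after taking the product with any closed manifold of dimension at least $3$. It follows that for every closed psc manifold the Bott-stabilised space of psc metrics is a periodic infinite loop space.
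\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Riem^+(M)$ be the space of Riemannian metrics of positive scalar curvature (psc) on a closed manifold $M$. For $d\geq 3$, connected sum defines a multiplication on $\Riem^+(S^d)$, and Walsh \cite{Walsh} refined it to an action of the little $d$-discs operad $E_d$. Ebert and Randal-Williams \cite[Theorem A]{ERW3} proved that, for $d\geq 6$, the union $\Riem^+(S^d)^{\mathrm{st}}$ of the invertible path components is an infinite loop space. Their argument says nothing about the other components, and it does not show that the infinite loop structure extends the $E_d$-structure. On the second point, Frenck \cite{Frenck} has shown that the underlying $H$-space multiplications agree. We construct a commutative structure on the whole space which does extend connected sum, and we gain a dimension.

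\begin{MainThm}\label{thmA}
For $d\geq 5$, the $E_d$-structure on $\Riem^+(S^d)$ given by connected sum extends to an $E_\infty$-structure. In particular $\Riem^+(S^d)^{\mathrm{st}}$ is an infinite loop space whose underlying $d$-fold loop structure is given by connected sum.
\end{MainThm}

An $E_\infty$-space is not assumed to be grouplike. The $E_d$-structure is defined in \S\ref{subsec:functor}. It follows Walsh's recipe, with the auxiliary metrics treated as a contractible space of choices. We do not carry out a comparison with his point-set model, nor do we compare our delooping with that of \cite{ERW3}. As $\Riem^+(S^2)$ and $\Riem^+(S^3)$ are contractible \cite{RS,BK}, the one dimension left open is $d=4$, where the space is now known to be disconnected \cite{KPT}.

\subsection{Cylinders and closed manifolds}

For a compact manifold $W$ and $g\in\Riem^+(\partial W)$, let $\Riem^+(W)_g$ be the space of psc metrics equal to $dt^2+g$ near the boundary. A psc metric on a cobordism is \emph{right stable} if gluing it to the incoming end of any other cobordism induces a weak equivalence of such spaces; see \S\ref{sec:stable}. The \emph{tangential $2$-type} of a connected $d$-manifold is the second Moore--Postnikov stage $\theta:B\to B\mathrm{O}(d)$ of its Gauss map. For $d \geq 5$ we attach an $E_\infty$-space $\cA_\theta$ to each such $\theta$.

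\begin{MainThm}\label{thmB}
Let $W:\emptyset\leadsto M$ be a connected cobordism of dimension $d\geq5$, with tangential $2$-type $\theta$. Assume that $M\to W$ is $2$-connected and that $\Riem^+(W)_g$ contains a right stable metric. Then $\Riem^+([0,1]\times M)_{g,g}$, with the $E_1$-structure given by concatenation, is equivalent as an $E_1$-space to the $E_\infty$-space $\cA_\theta$.
\end{MainThm}

Restricting to $d\geq 6$ and to the invertible components recovers \cite[Theorem B]{ERW3}. For closed manifolds we obtain the following.

\begin{MainThm}\label{thmC}
Let $M$ be a closed connected manifold of dimension $d\geq 5$ which admits a psc metric, and let $\theta$ be its tangential $2$-type. Then $\Riem^+(M)$ is weakly equivalent to the $E_\infty$-space $\cA_\theta$ in each of the following cases.
\begin{enumerate}[(i)]
\item $M$ is nullbordant in its normal $2$-type.
\item $M$ is simply connected.
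\item $M=N\times Y$, where $N$ admits a psc metric, $\dim N\geq 9$ and $\dim Y\geq 3$.
\end{enumerate}
\end{MainThm}

In case (i), Frenck \cite{Frenck} had constructed a homotopy associative and homotopy commutative $H$-space structure for $d\geq6$. Ebert and Wiemeler \cite{EW} conjecture that the homotopy type of a nonempty $\Riem^+(M)$ depends only on $d\geq 5$ and the $2$-type. They prove this for simply connected manifolds except in dimension $8$, where the case of $\CP^2\times\CP^2$ is left open. We settle that case in Proposition \ref{prop:CP}, and (ii) then follows from (i) and their theorem. Case (iii) confirms their conjecture for a class of manifolds with arbitrary fundamental groups.

\subsection{Group completeness and concordance}

The statement one would most like to have is that $\Riem^+(M)$ is an infinite loop space for every closed psc manifold of large dimension. In \cite[\S 9]{ERW3} this is derived from the conjecture that concordant psc metrics are isotopic. We prove neither statement; in particular we do not know whether $\pi_0\Riem^+(S^d)$ is a group. We do prove both after taking products.

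\begin{MainThm}\label{thmD}
Let $N$ and $Y$ be closed manifolds with $\dim Y\geq 3$. Let $h$ be a psc concordance from $g_0$ to $g_1$ on $N$, and let $\gamma$ be any metric on $Y$ for which $h+\gamma$ is psc. Then $g_0+\gamma$ and $g_1+\gamma$ lie in the same path component of $\Riem^+(N\times Y)$, and the concordance $h+\gamma$ is invertible up to isotopy.
\end{MainThm}

For example, $(Y,\gamma)$ can be a flat $3$-torus. There is no hypothesis on $N$, so the theorem applies to Ruberman's concordant but non-isotopic metrics in dimension four \cite{Rub}.

For a closed scalar-flat manifold $(Y,\gamma)$, write $\Riem^+(W)_g[Y^{-1}]$ for the mapping telescope of the maps $h\mapsto h+\gamma$ between the spaces $\Riem^+(W\times Y^n)_{g+\gamma^n}$. When $Y$ is a Ricci-flat Bott manifold this space was introduced in \cite[\S 1.1.1]{ERW2}, where index theory is used to show that it has many nontrivial homotopy groups.

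\begin{MainThm}\label{thmE}
Let $Y$ be a closed connected scalar-flat manifold of positive dimension. Let $M$ be any closed connected manifold with a psc metric $g$.
\begin{enumerate}[(i)]
\item There is a weak equivalence $\Riem^+([0,1]\times M)_{g,g}[Y^{-1}]\simeq\Omega_g(\Riem^+(M)[Y^{-1}])$.
\item The whole space $\Riem^+(M)[Y^{-1}]$ is an infinite loop space. Its weak homotopy type depends on $M$ only through the dimension and the tangential $2$-type.
\item If $Y$ is simply connected and spin, then $\Riem^+(M)[Y^{-1}]$ is weakly equivalent to its $(\dim Y)$-fold loop space.
\end{enumerate}
\end{MainThm}

\subsection{Outline of the proofs}

We use the stable metrics of \cite{ERW2}, but no cobordism categories. A right stable metric has a universal property, and this turns $H\mapsto \Riem^+(H)_g$ into a symmetric monoidal functor on the $\infty$-category of handlebodies with handles of index at most $2$, and their embeddings. We define $\cA_\theta$ as the colimit of this functor over handlebodies with a $\theta$-structure, so it is an $E_\infty$-space by construction. The functor is locally constant on the handlebodies whose structure map is $2$-connected. These are cofinal, by general position and the flag complex technique of Galatius and Randal-Williams \cite{GRW}. The idea of gaining commutativity by adding handles goes back to Tillmann \cite{Till}.

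For Theorem \ref{thmD} we place the concordance along a level set of a function on $Y$, and sweep the level set across $Y$. Away from the critical points a large gradient keeps the scalar curvature positive. Near them we use the curvature of a thin two-dimensional cap. Such caps are familiar from the study of circle actions \cite{Wie}, and a similar alternative between large gradient and positive curvature appears in \cite{AFH}. That products should force invertibility was suggested by the criteria of Freed--Teleman and Schommer-Pries for the invertibility of field theories; see \cite{SP}.

\subsection*{Outline of the paper}

In \S\ref{sec:stable} we collect facts about stable metrics. In \S\ref{sec:functor} we construct the functor, and in \S\ref{sec:cofinal} we prove cofinality. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}(i) are proved in \S\ref{sec:Einfty}. Theorem \ref{thmD} is proved in \S\ref{sec:conc}, which is independent of \S\S\ref{sec:functor}--\ref{sec:Einfty}. The remaining statements are proved in \S\ref{sec:closed}.

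\section{Recollections on stable metrics}\label{sec:stable}

\subsection{The stability condition}

For a compact manifold $W$ with collared boundary, let $\Riem^+(W)$ be the space of psc metrics which are products near $\partial W$. Restriction $\Riem^+(W)\to\Riem^+(\partial W)$ is a Serre fibration \cite[Theorem 1.1]{EF}, with fibres $\Riem^+(W)_g$. We write $h\simeq h'$, and say that the metrics are \emph{isotopic}, if they lie in the same path component of such a fibre. Cylinders glued to the boundary are suppressed from the notation.

Let $W:M_0\leadsto M_1$ be a cobordism. Following \cite{ERW2}, a metric $h\in\Riem^+(W)_{g_0,g_1}$ is \emph{right stable} if
\[
\mu(h,\_):\Riem^+(V)_{g_1,g_2}\lra\Riem^+(W\cup V)_{g_0,g_2},\qquad k\mapsto h\cup k,
\]
is a weak equivalence for all $V:M_1\leadsto M_2$ and all $g_2$. In that case every metric in the target is isotopic to some $h\cup k$, and $k$ is unique up to isotopy. We call $h$ \emph{left stable} if the reversed metric $h^{\op}$ on $W^{\op}$ is right stable, and \emph{stable} if it is both. We use three known facts.

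\begin{enumerate}[(S1)]
\item Product metrics on cylinders are stable \cite[Corollary 2.2]{BERW}. Right stability is constant along paths in $\Riem^+(W)$, even if the boundary metric moves. If $h$ is right stable, then $h\cup h'$ is right stable if and only if $h'$ is. See \cite[Lemmas 2.3.3 and 2.3.4]{ERW3}. The mirror statements hold for left stability.

\item Let $T$ be the disc bundle of a Euclidean vector bundle of rank at least $3$ over a closed Riemannian manifold. A metric connection and a torpedo metric on the fibre determine a metric on $T$. It is psc if the torpedo is thin enough. Whenever it is psc, it is right stable on $T:\emptyset\leadsto\partial T$, and we call it \emph{standard}. This is due to Chernysh \cite{Chernysh} and Korda\ss{} \cite[Theorem 3.1]{Kordass}; see \cite[\S 3.3]{EW} for this formulation. If $t$ is standard, $(Y,\gamma)$ is closed and $t+\gamma$ is psc, then $t+\gamma$ is standard on $T\times Y$.

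\item The trace of a surgery of codimension at least $3$ carries a right stable metric extending any incoming psc metric which is standard near the surgery sphere \cite[Lemma 3.4.1]{ERW2}. No other restriction on the dimension is needed; compare \cite[\S 5.2]{ERW3}. By (S1), (S2) and the fibration theorem, every $d$-manifold built from $\emptyset$ with handles of index at most $d-3$ therefore has a right stable metric.
\end{enumerate}

Suppose that $(W,k)$ contains in its interior a right stable piece $(T,t):\emptyset\leadsto\partial T$. Replacing it by another right stable piece with the same Riemannian boundary does not affect the left or right stability of $k$. Indeed, before and after the replacement, the gluing maps are weakly equivalent to those of $k|_{W\setminus T}$.

A surgery on $S^j\times D^{d-j}\subset\inter W$ is \emph{admissible} if $2\leq j\leq d-3$. It replaces one standard piece by another. If $W'$ is obtained from $W$ by admissible surgeries, then by (S2) any psc metric on $W$ can be turned into one on $W'$ by finitely many isotopies and such replacements. We say that the two metrics \emph{correspond}. Corresponding metrics have the same stability properties.

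\subsection{Good cobordisms}

Fix a fibration $\theta:B\to B\mathrm{O}(d)$ with $B$ connected and $d\geq5$. A \emph{$\theta$-structure} on a $d$-manifold $W$ is a bundle map $\ell_W:TW\to\theta^*\gamma_d$, where $\gamma_d$ is the universal bundle. Call a $\theta$-manifold \emph{good} if the underlying map to $B$ is $2$-connected. Call a $\theta$-cobordism \emph{good} if it and both of its ends map to $B$ by $2$-connected maps.

\begin{lem}\label{lem:double}
If $C:M_0\leadsto M_1$ is a good cobordism, then $C\cup C^{\op}$ is obtained from $[0,1]\times M_0$ by admissible surgeries.
\end{lem}

\begin{proof}
The manifold $Z=C\times[0,1]$ is a cobordism, relative to the boundary, from $V_0=[0,1]\times M_0$ to $V_1=C\cup C^{\op}$. Both inclusions $V_i\to Z$ are isomorphisms on $\pi_1$, and $\dim Z\geq6$. Hence $Z$ has a handle decomposition relative to $V_0$ with all indices between $2$ and $d-1$.

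The $2$-handles are attached along nullhomotopic circles, so they change $V_0$ by connected sum with $S^{d-2}$-bundles over $S^2$. These bundles can be taken to be trivial. If $w_2$ vanishes on $\pi_2(V_0)$, then it vanishes on $\pi_2(B)$ and so on $\pi_2(Z)$, and the nontrivial bundle cannot occur. Otherwise, the connected sums of $V_0$ with the two bundles are diffeomorphic relative to the boundary. A summand $S^2\times S^{d-2}$ is removed by an admissible surgery. The same reasoning applies to the $(d-1)$-handles, viewed from $V_1$. The remaining handles are traces of admissible surgeries.
\end{proof}

For $d\geq6$ the next lemma is \cite[Theorem 2.3.8(i)]{ERW3}, and the formal part of the proof is taken from \cite{ERW2}.

\begin{lem}\label{lem:leftright}
A psc metric on a good cobordism is right stable if and only if it is left stable. The same holds on any cylinder, where the stable metrics are those which are invertible up to isotopy.
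\end{lem}

\begin{proof}
By symmetry we may assume that $k$ is right stable. Consider first a cylinder. There is a $c$ with $k\cup c$ isotopic to a product metric. By (S1), $c$ is right stable, so there is a $k'$ with $c\cup k'$ isotopic to a product. Then $k\simeq k\cup c\cup k'\simeq k'$. Thus $k$ is invertible, and invertible metrics are clearly stable.

Now let $k$ be a right stable metric on a good cobordism $C$. By Lemma \ref{lem:double}, a product metric corresponds to a stable metric on $C\cup C^{\op}$. Write it up to isotopy as $k\cup c$. Then $c$ is right stable, and hence so is $c\cup k$. By Lemma \ref{lem:double} for $C^{\op}$, the metric $c\cup k$ corresponds to a right stable metric on a cylinder, so it is stable. Both $k\cup c$ and $c\cup k$ are thus left stable. The two-out-of-six property of weak equivalences shows that $k$ is left stable.
\end{proof}

\section{Psc metrics as a functor on manifolds}\label{sec:functor}

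We regard topological symmetric monoidal categories as symmetric monoidal $\infty$-categories \cite{HA}, and write $\cS$ for the $\infty$-category of spaces. Colimits in $\cS$ are homotopy colimits.

\subsection{The psc embedding category}

Let $\Mfd$ be the topological category of compact $d$-manifolds and smooth embeddings, with no condition at the boundary. It is symmetric monoidal under disjoint union.

For $h\in\Riem^+(H)_g$, let $\Riem^+(H;h)$ be the space of psc metrics $k$ such that $k-h$ vanishes to infinite order along $\partial H$. Stretching the collar shows that the inclusion $\Riem^+(H)_g\subset\Riem^+(H;h)$ is a weak equivalence, and we pass between the two freely.

Define a topological category $\cP$ as follows. An object is a pair $(H,h)$, with $h$ a right stable metric on $H:\emptyset\leadsto\partial H$. A morphism $(H,h)\to(H',h')$ is a pair
\[
(e,k)\in\Emb(H,H')\times\Riem^+(H';h')\quad\text{with}\quad e^*k=h.
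\]
The composite $(e',k')\circ(e,k)$ is $(e'e,k'')$, where $k''$ is $e'_*k$ on the image of $e'$ and $k'$ elsewhere. Disjoint unions of right stable metrics are right stable, as one sees by gluing in one summand at a time. So $\cP$ is symmetric monoidal. Note that $\cP(\emptyset,(H,h))=\Riem^+(H;h)$. Let $u:\emptyset\to(H,h)$ be the morphism given by $h$ itself.

Let $\cC(M,g)$ be the space of pairs $(s,c)$, where $s\geq0$ and $c$ is a psc metric on $\bR\times M$ which equals $dt^2+g$ outside $[0,s]\times M$. This is a topological monoid under concatenation, and it is our model for the $E_1$-space $\Riem^+([0,1]\times M)_{g,g}$.

Let $x=(H,h)$ have boundary metric $g$. Extend the inward collar vector field over $H$, and let $\rho_s:H\to H$, $s\geq0$, be its flow. The flow identifies $H\setminus\inter\rho_s(H)$ with $[0,s]\times\partial H$. We get a map of monoids
\begin{equation}\label{eq:conc}
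\cC(\partial H,g)\lra\cP(x,x)^{\op},\qquad (s,c)\longmapsto(\rho_s,(\rho_s)_*h\cup c).
\end{equation}

\begin{lem}\label{lem:mapping}
For $x=(H,h)$ and $x'=(H',h')$, the forgetful map and precomposition with $u$ give a weak equivalence
\[
\cP(x,x')\lra\Emb(H,H')\times\cP(\emptyset,x').
\]
\end{lem}

\begin{proof}
The map is the inclusion $(e,k)\mapsto(e,k)$. Compose with the morphisms \eqref{eq:conc} of $x'$ given by product metrics of length $s\in[0,1]$. This shows that on both sides we may restrict to embeddings into $\inter H'$. By the parametrised isotopy extension theorem, both sides are then fibre bundles over $\Emb(H,\inter H')$. The map of fibres over $e$ is the gluing map $\mu(h,\_)$ for the cobordism $H'\setminus\inter e(H)$. It is a weak equivalence because $h$ is right stable.
\end{proof}

\subsection{The functor}\label{subsec:functor}

The slice $\cP_{\emptyset/}$ under the unit object is a symmetric monoidal $\infty$-category. The objects $u:\emptyset\to(H,h)$ span a full symmetric monoidal subcategory $\cP^u$. Its mapping spaces are the homotopy fibres of $\cP(x,x')\to\cP(\emptyset,x')$ over $h'$. By Lemma \ref{lem:mapping}, the forgetful functor $\cP^u\to\Mfd$ is therefore fully faithful. Its essential image $\Mfd^{\mathrm{rst}}$ consists of the manifolds which admit a right stable metric. Inverting this equivalence, we obtain symmetric monoidal functors
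\[
\sigma:\Mfd^{\mathrm{rst}}\simeq\cP^u\lra\cP,\qquad F:=\cP(\emptyset,\sigma(-)):\Mfd^{\mathrm{rst}}\lra\cS.
\]
Explicitly, $F(H)\simeq\Riem^+(H)_g$ for any right stable $h\in\Riem^+(H)_g$, and the embedding $\emptyset\to H$ picks out the point $h$. An embedding $H\subset\inter H'$ induces the map $\mu(\_,k)$, where $k$ is a metric on the complement with $h\cup k\simeq h'$. Such a $k$ is right stable by (S1).

The disc $D^d$ is an $E_d$-algebra in $\Mfd^{\mathrm{rst}}$. Hence
\[
F(D^d)\simeq\Riem^+(D^d)_{g_\circ}\simeq\Riem^+(S^d)
\]
is an $E_d$-space, where $g_\circ$ is the round metric. This is the \emph{$E_d$-structure given by connected sum}. An $n$-ary operation consists of $n$ little discs in $D^d$, a psc metric on $D^d$ which is the torpedo metric on each of them, and an isotopy from that metric to the torpedo metric of $D^d$. It acts by replacing the $n$ torpedoes by $n$ given metrics. Lemma \ref{lem:mapping} says that the metric and the isotopy together form a contractible choice.

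\section{The cofinality theorem}\label{sec:cofinal}

\subsection{Statement of the result}

Let $d\geq5$, and let $\theta:B\to B\mathrm{O}(d)$ have $B$ connected and of type $(F_2)$. The latter means that $B$ receives a $2$-connected map from a finite complex. Let $\Mfd_\theta$ be the symmetric monoidal $\infty$-category of compact $\theta$-manifolds, as in \cite{AF}. Its mapping space $\Emb^\theta(H,W)$ consists of an embedding $e$ together with a path of bundle maps from $\ell_H$ to $\ell_W\circ De$.

Let $\cH\subset\Mfd_\theta$ be the full subcategory of manifolds built from $\emptyset$ with handles of index at most $2$. Let $\cG\subset\cH$ be the full subcategory of the good ones. An object $H$ of $\cH$ has a spine of codimension at least $3$. So $\partial H\to H$ is $2$-connected, and if $H\subset\inter W$ then $W\setminus\inter H\to W$ is $2$-connected.

\begin{thm}\label{thm:cofinal}
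The inclusion $\cG\subset\cH$ is cofinal, and $\cG$ is weakly contractible.
\end{thm}

\subsection{Embedding parallel handles}

Let $H\subset H^+$ in $\cH$ be given by attaching finitely many disjoint handles $D^j\times D^{d-j}$ of one index $j\leq2$. Choose disjoint discs $\Delta_s\subset\inter D^{d-j}$ for $s\in\bN$. Let $I$ be the poset of nonempty finite sequences of distinct natural numbers, ordered by passing to subsequences. For $S\in I$ let $H^S\subset H^+$ be the union of $H$ and the thin handles $D^j\times\Delta_s$ with $s\in S$, with corners smoothed. This is an $I$-diagram in $\cH$ under $H$.

We use \cite[Theorem 6.2]{GRW} in the following special case. Let $X_0$ be a nonempty space with an open symmetric relation $\perp$. Let $X_p\subset X_0^{p+1}$ be the space of tuples with $x_a\perp x_b$ for $a<b$. Suppose that for any finitely many points $x_a$ there is an $x$ with $x_a\perp x$ for all $a$. Then the semi-simplicial space $X_\bullet$ has weakly contractible realisation. Taking $X_0=\bN$ and the relation $\neq$ shows that $I$ is weakly contractible.

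\begin{prop}\label{prop:descent}
For every good compact $\theta$-manifold $W$, restriction gives an equivalence
\[
\colim_{S\in I^{\op}}\Emb^\theta(H^S,W)\lra\Emb^\theta(H,W).
\]
In particular, every object of $\cH$ has a $\theta$-embedding into $W$.
\end{prop}

\begin{proof}
We may use embeddings into $\inter W$. The restriction maps are then fibrations. Fix a point of the target, with underlying embedding $e$. We must show that the colimit of the fibres over it is contractible.

Let $D_s$ be the union of the cores of the thin handles with label $s$. Let $X_s$ be the space of triples consisting of
\begin{enumerate}[(i)]
\item an embedding $f:D_s\to\inter W$ which fits together smoothly with $e$ along $\partial D_s$ and otherwise misses $e(H)$;
\item a bundle isomorphism $\hat f:TH^+|_{D_s}\to f^*TW$ which extends $Df$ and fits together with $De$;
\item a path of bundle maps from $\ell_{H^+}|_{D_s}$ to $\ell_W\circ\hat f$ which extends the given path over $\partial D_s$.
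\end{enumerate}
By uniqueness of tubular neighbourhoods, restriction to the cores is a weak equivalence from the fibre for $S$ to the subspace of $\prod_{s\in S}X_s$ on which the cores have disjoint images. These equivalences are natural in $S$.

Put $X_0=\coprod_sX_s$. Declare two points to be related if they have different labels and disjoint images; this is an open condition. The colimit in question is then the barycentric subdivision of the realisation of $X_\bullet$. It remains to find, for any finite set of points of $X_0$, a point related to all of them.

Choose an unused label $s$. Since $W\to B$ is $2$-connected and $j\leq2$, the map $e|_{\partial D_s}$ extends to a continuous map $f:D_s\to W$, with a homotopy to the given map to $B$ which extends the given homotopy over $\partial D_s$. Covering this homotopy by bundle maps produces a bundle isomorphism $\hat f$ extending $De$, and a path as in (iii).

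Next we deform these data relative to $\partial D_s$. As $(W,W\setminus\inter e(H))$ is $2$-connected, we can push $f$ off $\inter e(H)$. As $2j<d$, general position makes $f$ an embedding as in (i) which misses the finitely many given cores. Finally, the space of linear injections $\bR^j\to\bR^d$ is $(d-j-1)$-connected, and $d-j-1\geq j$. So $\hat f$ can be deformed until it extends $Df$. This gives the required point.

For the last claim, apply the result to one handle at a time.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cofinal}}

By \cite[Theorem 4.1.3.1]{HTT}, we must show that the classifying space
\[
L(H):=|\cG_{H/}|\simeq\colim_{G\in\cG}\Emb^\theta(H,G)
\]
is contractible for all $H\in\cH$. The case $H=\emptyset$ then gives the second claim. We use downward induction on the connectivity of $H\to B$. If this map is $2$-connected, then $\cG_{H/}$ has an initial object.

Suppose that $H\to B$ is $(j-1)$-connected, where $0\leq j\leq2$; for $j=0$ this is no condition. As $B$ is of type $(F_2)$, attaching finitely many $j$-cells makes the map $j$-connected \cite[\S 1]{WallFin}. The attaching spheres can be embedded disjointly in $\partial H$. Since $\pi_{j-1}\mathrm{O}(d-j)\to\pi_{j-1}\mathrm{O}(d)$ is onto for $j=1,2$, they can be framed so that the $\theta$-structure extends over the resulting handles. We obtain $H\subset H^+$ as above, with $H^+\to B$ a $j$-connected map.

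Each $H^S$ is obtained from a copy of $H^+$ by attaching further $j$-handles, so $H^S\to B$ is $j$-connected too. By induction $L(H^S)\simeq*$. Proposition \ref{prop:descent} and an interchange of colimits give
\[
L(H)\simeq\colim_{S\in I^{\op}}L(H^S)\simeq|I|\simeq*. \qed
\]

\section{\texorpdfstring{$E_\infty$}{E-infinity}-structures on spaces of psc metrics}\label{sec:Einfty}

\subsection{The construction}

Let $\theta$ be as in \S\ref{sec:cofinal}. By (S3), every object of $\cH$ admits a right stable metric. So $F$ defines a symmetric monoidal functor $\cH\to\cS$, and we put
\[
\cA_\theta:=\colim_{H\in\cH}F(H).
\]
Consider a symmetric monoidal functor from a small symmetric monoidal $\infty$-category to a presentably symmetric monoidal one. Its colimit is a commutative algebra, and the map to the constant functor at the colimit is a map of lax symmetric monoidal functors. This is operadic left Kan extension \cite[\S 3.1.3]{HA}. Hence $\cA_\theta$ is an $E_\infty$-space.

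\begin{thm}\label{thm:value}
For every $G\in\cG$, the canonical map $F(G)\to\cA_\theta$ is an equivalence.
\end{thm}

\begin{proof}
By Theorem \ref{thm:cofinal}, it suffices to show that $F$ sends each morphism of $\cG$ to an equivalence. The complement of a $\theta$-embedding $G\subset\inter G'$ is a good cobordism. The induced map is $\mu(\_,k)$ for a right stable metric $k$ on it. By Lemma \ref{lem:leftright}, $k$ is left stable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $B=E\mathrm{O}(d)$, so that $\theta$-structures are framings. The framed disc $D^d$ is good, and it is an $E_d$-algebra in $\cH$. Evaluate the monoidal transformation from $F$ to the constant functor at this algebra. We obtain a map of $E_d$-spaces $F(D^d)\to\cA_\theta$, where the target has the $E_d$-structure underlying its $E_\infty$-structure. This map is an equivalence by Theorem \ref{thm:value}. The invertible components of an $E_\infty$-space form an infinite loop space.
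\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}(i)]
Let $G\subset M$ be the union of the handles of index at most $2$ in a handle decomposition. Then $G\in\cG$. The double $G\cup G^{\op}$ is nullbordant in the normal $2$-type of $M$, and its structure map is $2$-connected. In dimension at least $5$, bordant closed manifolds with $2$-connected structure maps have weakly equivalent spaces of psc metrics \cite[Theorem 1.5]{EF}. Hence
\[
\Riem^+(M)\simeq\Riem^+(G\cup G^{\op})\simeq F(G)\simeq\cA_\theta,
\]
where the middle equivalence glues in the reverse of a right stable metric.
\end{proof}

\subsection{Comparison with concatenation}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $G\subset\inter W$ be the union of the handles of index at most $2$, so that $G\in\cG$. Choose a right stable $h_0\in\Riem^+(G)_{g_0}$. The given right stable metric on $W$ is isotopic to $h_0\cup k$, where $k$ is a right stable metric on the good cobordism $C=W\setminus\inter G$. By Lemma \ref{lem:leftright}, $k$ is stable.

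The space $\Riem^+(C)_{g_0,g}$, with collars of variable length, is a bimodule over $\cC(\partial G,g_0)$ and $\cC(M,g)$. Stability of $k$ says that both orbit maps at $k$ are weak equivalences. So the two monoids are equivalent as $E_1$-spaces. It remains to identify $\cC(\partial G,g_0)$ with $\cA_\theta$.

Put $\cP_\theta=\cP\times_{\Mfd}\Mfd_\theta$. The functor $\sigma$ lifts to a symmetric monoidal functor $\cH\to\cP_\theta$. Define a presheaf on $\cP_\theta$ by
\[
\widetilde F(z)=\colim_{H\in\cH}\cP_\theta(z,\sigma H).
\]
The Yoneda embedding is symmetric monoidal for Day convolution, so $\widetilde F$ is a commutative algebra in presheaves. In other words, it is a lax symmetric monoidal functor $\cP_\theta^{\op}\to\cS$. It therefore lifts to a functor to modules over $\widetilde F(\emptyset)=\cA_\theta$.

Let $x=\sigma G=(G,h_0)$. By Lemma \ref{lem:mapping} and Theorems \ref{thm:cofinal} and \ref{thm:value},
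\[
\widetilde F(x)\simeq\colim_{G'\in\cG}\bigl(\Emb^\theta(G,G')\times F(G')\bigr)\simeq L(G)\times\cA_\theta\simeq\cA_\theta.
\]
This equivalence is the module map $u^*:\widetilde F(x)\to\widetilde F(\emptyset)$. It sends the class $\iota$ of $\mathrm{id}_x$ to the class of $h_0$, which is the unit. Thus $\widetilde F(x)$ is a free $\cA_\theta$-module on $\iota$.

The composite of \eqref{eq:conc} with the forgetful map to $\Emb(G,G)$ factors through the contractible monoid $[0,\infty)$. So \eqref{eq:conc} lifts to $\cP_\theta$, and we get maps of $E_1$-spaces
\[
\cC(\partial G,g_0)\lra\cP_\theta(x,x)^{\op}\lra\End_{\cA_\theta}(\widetilde F(x))\simeq\cA_\theta.
\]
The last equivalence is $\psi\mapsto u^*\psi(\iota)$. Hence the composite sends $c$ to the image of $h_0\cup c\in F(G)$. It is an equivalence by right stability of $h_0$ and Theorem \ref{thm:value}.
\end{proof}

\section{Concordance and isotopy after taking products}\label{sec:conc}

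\subsection{Statement of the result}

For a closed manifold $N$, let
\[
\cD(N)=\colim_{L\to\infty}\Riem^+([-L,L]\times N)
\]
be the space of psc metrics $h$ on $\bR\times N$ of the form $dt^2+h_\pm$ for $\pm t\gg0$. The map $h\mapsto(h_-,h_+)$ is a Serre fibration. Let $\cD(N)_g$ be the subspace on which $h_-=g$; the other end is free.

\begin{thm}\label{thm:family}
Let $Y$ be closed with $\dim Y\geq3$, and let $\cK\subset\cD(N)_g$ be compact. Let $\gamma$ be a metric on $Y$ such that $h+\gamma$ is psc for all $h\in\cK$. Then the map
\[
\cK\lra\cD(N\times Y)_{g+\gamma},\qquad h\longmapsto h+\gamma,
\]
is homotopic to the constant map at the product metric.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thmD} from Theorem \ref{thm:family}]
Take $\cK=\{h\}$. We get a path in $\cD(N\times Y)$ from $h+\gamma$ to $dt^2+g_0+\gamma$. Its restriction to the right-hand end is an isotopy from $g_1+\gamma$ to $g_0+\gamma$. By (S1) the path also shows that $h+\gamma$ is stable, and hence invertible by Lemma \ref{lem:leftright}.
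\end{proof}

\subsection{A metric and a function on \texorpdfstring{$Y$}{Y}}

Norms of bilinear forms are operator norms. For a $2$-plane $\Pi\subset T_yY$, let $\gamma_\Pi$ be the form which is $\gamma$ on $\Pi$ and zero on $\Pi^\perp$.

\begin{lem}\label{lem:model}
Let $Y$ be closed of dimension $n\geq3$, and let $\eps>0$. There are a metric $\gamma$ and a smooth function $\phi$ on $Y$ with the following property. At each point there are a number $\kappa\geq0$, a $2$-plane $\Pi$ and a semidefinite symmetric form $P$ such that
\begin{enumerate}[(a)]
\item $|\Ric_\gamma-\kappa\gamma_\Pi|\leq\eps$;
\item $|\nabla^2\phi-P|\leq\eps$ and $|P|\leq\eps\kappa$;
\item $|\nabla\phi|\geq1/\eps$ or $\kappa\geq1/\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{The cap.} Choose a smooth function $\omega$ on $[0,\infty)$ with $\omega=\sin$ on $[0,1]$ and $\omega''<0$ on $(0,2)$. Require that $\omega'(x)=e^{-1/(2-x)}$ for $x$ just below $2$, and that $\omega'=0$ on $[2,\infty)$. Then $\omega'$ is bounded by a constant multiple of $|\omega''|$ on $[1,\infty)$. For $a>0$, the surface
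\[
S_a=(\bR^2,\ d\rho^2+a^2\omega(\rho/a)^2d\vartheta^2)
\]
has Gauss curvature $\kappa_a=-\omega''/(a^2\omega)\geq0$, evaluated at $\rho/a$. This equals $a^{-2}$ for $\rho\leq a$.

Choose a smooth convex function $b$ on $[0,\infty)$ with $b=0$ near $0$ and $b'=1$ on $[1,\infty)$. Put $b_a(\rho)=ab(\rho/a)$, so that $0\leq b_a\leq\rho$. On $S_a$, the Hessian of $b_a$ has eigenvalues $b''/a$ and $b'\omega'/(a\omega)$. So for a constant $C_0$ independent of $a$,
\begin{equation}\label{eq:cap}
\nabla^2b_a\geq0\qquad\text{and}\qquad|\nabla^2b_a|\leq C_0\,a\,\kappa_a.
\end{equation}

\emph{The construction.} Take a Morse function on $Y$. As $n\geq3$, its Hessian at each critical point is definite on some $2$-plane. So near that point the function is $\mathrm{const}\pm r^2+Q(y)$. Here $(r,\vartheta)$ are polar coordinates on $\bR^2$, and $Q$ is a nondegenerate quadratic form in $y\in\bR^{n-2}$. After multiplying the function by a constant, these charts are as large as we please.

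Replace $r^2$ by a function $\beta(r)$ which is constant on $[0,2]$, has $\beta'>0$ on $(2,\infty)$, and equals $r^2$ for $r\geq3$. Cut off this change where $|y|$ is so large that $dQ$ dominates the derivative of the cut-off. We get a function $f$ on $Y$, and disjoint boxes $\{r\leq6,|y|\leq4\}$ on which $f=\mathrm{const}\pm\beta(r)+Q(y)$. All critical points of $f$ lie in the sets $\{r\leq2,y=0\}$. Choose a metric $\gamma_0$ on $Y$ which equals $dr^2+\omega(r)^2d\vartheta^2+|dy|^2$ on the boxes.

On each box choose cut-off functions $\chi$ and $\psi$ with values in $[0,1]$, each a product of a function of $r$ and a function of $y$. The function $\chi$ is $1$ on $\{r\leq4,|y|\leq2\}$ and is supported in the interior of the box. The function $\psi$ is $1$ on $\{r\leq3,|y|\leq1\}$ and is supported in $\{r<4,|y|<2\}$.

We choose positive constants $\eta,\lambda,\delta,\Lambda$, in this order, with $\delta\leq1\leq\Lambda$. Outside the boxes put $\gamma=\Lambda^2\gamma_0$ and $\phi=\lambda\Lambda f$. On a box put
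\[
\rho=\Lambda r,\qquad v=\Lambda y,\qquad a=\delta^{\chi}\Lambda^{1-\chi},\qquad w=a\,\omega(\rho/a),
\]
\[
\gamma=d\rho^2+|dv|^2+w^2d\vartheta^2,\qquad \phi=\lambda\bigl(\Lambda f\pm\eta\,\psi\,b_\delta(\rho)\bigr),
\]
with the same sign as in $f$. These formulas are smooth along $r=0$, and they agree with the outer ones near the boundary of the box. On the support of $\psi$ we have $a=\delta$, so the metric there is that of $S_\delta\times\bR^{n-2}$.

On a box take $\kappa=\kappa_a$, let $\Pi$ be the $(\rho,\vartheta)$-plane, and let $P=\pm\lambda\eta\psi\nabla^2b_\delta$. Outside the boxes take $\kappa=0$ and $P=0$.

\emph{Condition (c).} On a box, the components of $\nabla\phi/\lambda$ in the directions $\rho$ and $v$ are
\[
\pm\bigl(\beta'+\eta\psi b_\delta'+\eta(\partial_r\psi)\,b_\delta/\Lambda\bigr)\qquad\text{and}\qquad\nabla Q\pm\eta(\nabla_y\psi)\,b_\delta/\Lambda.
\]
On the support of $\psi$ we have $b_\delta/\Lambda\leq4$. Also $\partial_r\psi$ vanishes for $r\leq3$, and $\nabla_y\psi$ vanishes for $|y|\leq1$. Fix $\eta$ so small that the terms involving derivatives of $\psi$ are at most half of $\beta'$ and of $|\nabla Q|$ respectively. Then $|\nabla\phi|\geq c\lambda$ everywhere on $Y$ outside the sets $\{\rho\leq\delta,|y|\leq1\}$, where $c>0$ is independent of $\lambda,\delta,\Lambda$. On those sets $\kappa=\delta^{-2}$.

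Choose $\lambda$ with $c\lambda\geq1/\eps$. Then choose $\delta$ with $\delta^2\leq\eps$ and $\lambda\eta C_0\delta\leq\eps$. This gives (c). By \eqref{eq:cap} it also gives $|P|\leq\eps\kappa$.

\emph{Conditions (a) and (b).} We let $\Lambda\to\infty$, and write $o(1)$ for terms which tend to zero uniformly. Outside the boxes, $\Ric_\gamma$ and $\nabla^2\phi$ are $o(1)$. On a box, the first and second derivatives of $u=\log a$ in $(\rho,v)$ are $O(\Lambda^{-1}\log\Lambda)$.

For $r\geq2$ we have $w=\omega(2)a$ and $\kappa=0$. So there the first and second derivatives of $w$, divided by $w$, are $o(1)$. For $r\leq4$ the function $a$ is independent of $\rho$. Writing $x=\rho/a$ and using indices $i,j$ for derivatives in $v$, we find $w_{\rho\rho}/w=-\kappa$ and
\begin{gather*}
\frac{w_i}{w}=\Bigl(1-\frac{x\omega'}{\omega}\Bigr)u_i,\qquad
\frac{w_{\rho i}}{w}=-\frac{x\omega''}{a\omega}u_i,\\
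\frac{w_{ij}}{w}=\Bigl(1-\frac{x\omega'}{\omega}\Bigr)(u_{ij}+u_iu_j)+\frac{x^2\omega''}{\omega}u_iu_j.
\end{gather*}
The coefficients are bounded functions of $x$, and $a\geq\delta$. So these three quantities are $o(1)$. The Ricci tensor of $\gamma$ is $-\nabla^2w/w$ on the flat base and $-\Delta w/w$ on the circle, with derivatives taken in the base. Hence $\Ric_\gamma=\kappa\gamma_\Pi+o(1)$.

The Hessian of $\Lambda f$ is $O(\Lambda^{-1})$ on the base. On the circle it is $\langle\nabla(\Lambda f),\nabla w\rangle/w$. This is $o(1)$ by the above, since $f$ is independent of $\rho$ for $r\leq2$. On $S_\delta\times\bR^{n-2}$ we have $\nabla^2(\psi b_\delta)=\psi\nabla^2b_\delta+O(\Lambda^{-1})$, because $\psi$ is independent of $\rho$ wherever $w$ is not constant. Thus $\nabla^2\phi=P+o(1)$. So (a) and (b) hold for large $\Lambda$.
\end{proof}

\begin{lem}\label{lem:hyper}
Given $m$ and $C\geq1$, the following holds for all sufficiently small $\eps$, with $(\gamma,\phi)$ as in Lemma \ref{lem:model}. Let $Z$ be a Riemannian $m$-manifold with a function $\tau$, such that
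\[
\scal_Z\geq C^{-1},\qquad|\Ric_Z|\leq C,\qquad C^{-1}\leq|\nabla\tau|\leq C,\qquad|\nabla^2\tau|\leq C.
\]
Then the hypersurface $\Sigma=\{\tau(z)=\phi(y)\}\subset Z\times Y$ has positive scalar curvature.
\end{lem}

\begin{proof}
Put $\xi^2=|\nabla\tau|^2+|\nabla\phi|^2$. The hypersurface has unit normal $\nu=(\nabla\tau-\nabla\phi)/\xi$ and second fundamental form $A=(\nabla^2\tau-\nabla^2\phi)|_{T\Sigma}/\xi$. The Gauss equation reads
\[
\scal_\Sigma=\scal_Z+\scal_Y-2\Ric(\nu,\nu)+(\tr A)^2-\tr(A^2).
\]
By (a), $\scal_Y\geq2\kappa-n\eps$ and $\Ric_Y(\nabla\phi,\nabla\phi)\leq(\kappa+\eps)|\nabla\phi|^2$. Hence
\[
\scal_Y-2\Ric(\nu,\nu)\geq-(n+2)\eps+\xi^{-2}\bigl(2\kappa|\nabla\tau|^2-2C^3\bigr).
\]
By (b), $\xi A=E-P|_{T\Sigma}$ with $|E|\leq C+1$. The form $P|_{T\Sigma}$ is semidefinite, so the square of its trace is at least the trace of its square. Therefore
\[
\xi^2\bigl((\tr A)^2-\tr(A^2)\bigr)\geq-C_1(1+|P|)\geq-C_1(1+\eps\kappa),
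\]
where $C_1$ depends only on $C$, $m$ and $n$. If $C_1\eps\leq C^{-2}$, we obtain
\[
\scal_\Sigma\geq C^{-1}-(n+2)\eps+\xi^{-2}\bigl(C^{-2}\kappa-C_2\bigr),\qquad C_2=2C^3+C_1.
\]
Now use (c), with $\eps$ small. If $\kappa\geq1/\eps$, the last term is nonnegative. If $|\nabla\phi|\geq1/\eps$, it is at least $-C_2\eps^2$. In both cases $\scal_\Sigma>0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:family}}

The metrics $\gamma$ allowed in the theorem form a path-connected space: scale two of them up, and then interpolate linearly. By transport in the fibration $h\mapsto h_-$, it suffices to prove the theorem for one allowed metric of our choice.

For $h\in\cK$, let $Z=(\bR\times N,h)\times\bR$, with coordinates $t$ and $u$ on the two lines. The functions $\tau=t\sin\alpha+u\cos\alpha-c$, for $\alpha\in[0,\pi/2]$ and $c\in\bR$, satisfy the hypotheses of Lemma \ref{lem:hyper} with a constant independent of $h,\alpha,c$. Choose $(\gamma,\phi)$ accordingly, and put $\gamma'=\gamma+d\phi^2$.

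Write $h=dt^2+q$, so that $q=h_\pm$ for $\pm t\gg0$. For a real function $\Phi$ on $\bR\times Y$ or on $Y$, let $\Phi^*q$ be the pullback of $q$ along $\Phi\times\mathrm{id}_N$. For $c=0$, parametrise the hypersurface $\{\tau=\phi\}$ by $\bR\times N\times Y$, with coordinate $s$ on the line, by
\[
t=\phi\sin\alpha+s\cos\alpha,\qquad u=\phi\cos\alpha-s\sin\alpha.
\]
Then $dt^2+du^2=ds^2+d\phi^2$, so the induced psc metric is
\[
G_\alpha=ds^2+\gamma'+(\phi\sin\alpha+s\cos\alpha)^*q.
\]
We have $G_0=h+\gamma'$, so $\gamma'$ is an allowed metric. For $\alpha<\pi/2$, the metrics $G_\alpha$ form a path in $\cD(N\times Y)_{g+\gamma'}$.

Taking instead $\alpha=\pi/2$ and arbitrary $c$ shows that
\[
G^c=\gamma'+(\phi+c)^*q
\]
is a psc metric on $N\times Y$. There is an $L$ with $G^c=h_\pm+\gamma'$ for $\pm c\geq L$ and all $h\in\cK$. So the $G^c$ form a compact family.

Fix a smooth nondecreasing function $\zeta:\bR\to\bR$ which is the identity on $[-L,L]$ and is constant near $\pm\infty$. Follow the path $G_\alpha$ until $\varepsilon=\cos\alpha$ is small. On each slab $|s-s_0|\leq1$, both $G_\alpha$ and $ds^2+G^{\zeta(\varepsilon s)}$ are $O(\varepsilon)$-close in $C^2$ to the psc product $ds^2+G^{\varepsilon s_0}$. They also agree for large $|s|$. So the straight line between them lies in $\cD(N\times Y)_{g+\gamma'}$.

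Finally, deform $\zeta$ linearly to the constant function $-L$. For small $\varepsilon$, the metrics $ds^2+G^{\zeta(\varepsilon s)}$ remain psc by the same closeness argument, and their left-hand end remains $g+\gamma'$. The deformation ends at $ds^2+g+\gamma'$. All steps are continuous in $h$, and one $\varepsilon$ works for all of $\cK$. \qed

\section{Closed manifolds}\label{sec:closed}

\subsection{Products}

\begin{lem}\label{lem:product}
Let $k$ be any psc metric on a good cobordism $C$ of dimension at least $5$. Let $(Y,\gamma)$ be a closed manifold of dimension at least $3$, or a round $S^2$. If $k+\gamma$ is psc, then it is stable.
\end{lem}

\begin{proof}
For a concordance $c$, the product $c+\gamma$ is stable whenever it is psc. If $\dim Y\geq3$ this is Theorem \ref{thmD}. If $Y=S^2$, shrink the sphere, deform $c$ linearly to a product metric, and use (S1).

By Lemma \ref{lem:double}, $k\cup k^{\op}$ corresponds to a concordance $c$. By (S1) we may scale up $\gamma$. Then the finitely many isotopies involved remain psc after adding $\gamma$, and the standard pieces remain standard by (S2). As $c+\gamma$ is stable, so is $(k\cup k^{\op})+\gamma$. Likewise $(k^{\op}\cup k)+\gamma$ is stable. The two-out-of-six property finishes the proof.
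\end{proof}

Let $N$ be a closed connected psc manifold of dimension $d\geq9$, with tangential $2$-type $\theta$. Choose $G\in\cG$. Embed a finite $2$-complex homotopy equivalent to $G$ into $\bR^5$. The boundary of a regular neighbourhood is a closed $4$-manifold with a $2$-connected map to $G$. As $d\geq9$, we can homotope this map to two disjoint embeddings into $\inter G$. Let $T$ and $T'$ be disjoint closed tubular neighbourhoods, with standard metrics $t$ and $t'$. Let $g_T$ be the boundary value of $t$. None of these choices involves $N$, except through $\theta$.

By Proposition \ref{prop:descent}, $G$ has a $\theta$-embedding into $N$. The complement of the interiors of $T$ and $T'$ is a good cobordism. By (S2), $N$ has a psc metric of the form $t\cup k\cup t'^{\op}$. Let $(Y,\gamma)$ be closed with $\dim Y\geq3$, and suppose that the product of this metric with $\gamma$ is psc. By (S2) and Lemma \ref{lem:product}, the gluing map
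\begin{equation}\label{eq:split}
\begin{aligned}
\Riem^+([0,1]\times\partial T\times Y)_{g_T+\gamma,\,g_T+\gamma}&\lra\Riem^+(N\times Y),\\
c&\longmapsto(t+\gamma)\cup c\cup(k+\gamma)\cup(t'^{\op}+\gamma),
\end{aligned}
\end{equation}
is a weak equivalence.

\begin{proof}[Proof of Theorem \ref{thmC}(iii)]
Take $\gamma$ large. The manifold $T\times Y$ has the same tangential $2$-type as $N\times Y$. Its boundary inclusion is $2$-connected, and it carries the right stable metric $t+\gamma$. So Theorem \ref{thmB} applies to the source of \eqref{eq:split}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmE}]
Replacing $Y$ by $Y^3$ does not change the telescopes. So in (i) and (ii) we may assume that $\dim Y\geq3$. Write $R(N)=\Riem^+(N)[Y^{-1}]$.

For (i), restriction to the right-hand end gives homotopy fibre sequences
\[
\Riem^+([0,1]\times M\times Y^n)_{g+\gamma^n,\,g+\gamma^n}\lra\cD(M\times Y^n)_{g+\gamma^n}\lra\Riem^+(M\times Y^n),
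\]
compatible with increasing $n$. By Theorem \ref{thm:family}, the telescope of the middle terms is weakly contractible. This proves (i).

For (ii), we have $R(M)\simeq R(M\times Y^n)$, so we may assume that $\dim M\geq9$. Take $N=M$ above. The maps \eqref{eq:split} for the powers of $Y$ commute with the maps in the telescopes. Together with (i), they give
\begin{equation}\label{eq:deloop}
R(M)\simeq\Omega_{g_T}R(\partial T).
\end{equation}
The right-hand side depends only on the dimension and the $2$-type of $M$. Moreover $\partial T$ is again a closed connected psc manifold, so we may repeat the argument indefinitely. Each space which occurs is itself a loop space, so its base-point can be moved by translation. We obtain an $\Omega$-spectrum with zeroth space $R(M)$.

For (iii), we may again assume that $\dim M\geq9$. The manifolds $M$ and $M\times Y$ have the same stable $2$-type, and the passage to $\partial T$ in \eqref{eq:deloop} preserves it. Apply \eqref{eq:deloop} $\dim Y$ times, starting from $M\times Y$. This gives
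\[
R(M)\simeq R(M\times Y)\simeq\Omega^{\dim Y}R(M'),
\]
where $M'$ has the same dimension and $2$-type as $M$. By (ii), $R(M')\simeq R(M)$.
\end{proof}

\subsection{Simply connected manifolds}

Ebert and Wiemeler \cite[Theorems A and B]{EW} prove the following. If $M$ is a simply connected closed psc manifold of dimension $d\geq5$, then $\Riem^+(M)\simeq\Riem^+(M_0)$ for a nullbordant simply connected $M_0$ of the same $2$-type. The only possible exception is that $d=8$, $M$ is not spin, and $\Riem^+(M)\simeq\Riem^+(\CP^2\times\CP^2)$. As $\CP^2\times S^4$ is nullbordant, Theorem \ref{thmC}(ii) follows from Theorem \ref{thmC}(i) and the next result.

\begin{prop}\label{prop:CP}
There is a weak equivalence $\Riem^+(\CP^2\times\CP^2)\simeq\Riem^+(\CP^2\times S^4)$.
\end{prop}

\begin{proof}
Write $P=\CP^2$. By \cite[Theorems 2.6 and 3.1]{EW}, the weak homotopy type of $\Riem^+(E)$, for $E$ a simply connected non-spin $8$-manifold, depends only on the class of $E$ in $\Omega_8^{\mathrm{SO}}$ modulo $[\CP^4]$ and $[\HP^2]$. The Pontrjagin numbers $(p_1^2,p_2)$ of $\HP^2$, $P\times P$ and $\CP^4$ are $(4,7)$, $(18,9)$ and $(25,10)$. Hence $[\HP^2]=3[P\times P]-2[\CP^4]$. Orient the K3 surface $K$ so that its signature is $16$. Then $[P\times K]=16[P\times P]$, and $16\equiv1\bmod3$. So it suffices to show that $\Riem^+(P\times K)\simeq\Riem^+(P\times S^4)$.

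For a closed simply connected oriented $4$-manifold $X$, let $X^\circ$ be the complement of two open discs. Then $P\times X^\circ$ is a good cobordism from $P\times S^3$ to itself, for $B=B\mathrm{SO}(8)$. Give it the psc metric $k_X=\delta g_P+\gamma_X$. Here $g_P$ is the Fubini--Study metric, $\gamma_X$ is a round cylinder near both ends, and $\delta$ is small. By (S1), the stability of $k_X$ does not depend on these choices. The two removed pieces $P\times D^4$ carry standard metrics $t_2$ and $t_2'$ with matching boundary values.

We claim that $k_{S^2\times S^2}$ is stable. The metric $m=t_2\cup k_{S^2\times S^2}\cup t_2'^{\op}$ on $E=P\times S^2\times S^2$ is isotopic to the product of $g_P$ with two round metrics. In $P\times S^2$, take disjoint tubular neighbourhoods $T$ and $T'$ of $\CP^1\times\{p\}$ and $\CP^1\times\{p'\}$. Their complement is a good cobordism for $B=B\mathrm{SO}(6)$. Isotope the product metric on $P\times S^2$ to be standard on $T$ and $T'$, and apply Lemma \ref{lem:product} with $Y=S^2$. We find that $m\simeq t_1\cup k_1$, where $t_1$ is standard on $T\times S^2$ and $k_1$ is left stable.

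We may assume that the piece $P\times D^4$ carrying $t_2'$ is disjoint from $T\times S^2$. Then $k_1\simeq k\cup t_2'^{\op}$, where $k$ is a left stable metric on a good cobordism. By Lemma \ref{lem:leftright}, $k$ is stable, so $t_1\cup k$ is right stable. Both $t_1\cup k$ and $t_2\cup k_{S^2\times S^2}$ become isotopic to $m$ after gluing on the left stable metric $t_2'^{\op}$. So they are isotopic to each other. By (S1), $k_{S^2\times S^2}$ is right stable, and by Lemma \ref{lem:leftright} it is stable.

Simply connected closed $4$-manifolds with isomorphic intersection forms are stably diffeomorphic \cite{Wall4}. So for large $l$ and $X=\overline{K}\,\sharp\,l(S^2\times S^2)$, the manifold $K\,\sharp\,X$ is a connected sum of copies of $S^2\times S^2$. By the claim, both $k_K\cup k_X$ and $k_X\cup k_K$ are stable. By two-out-of-six, $k_K$ is stable. Gluing on $t_2'^{\op}$ and on $k_K\cup t_2'^{\op}$ now gives weak equivalences
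\[
\Riem^+(P\times S^4)\longleftarrow\Riem^+(P\times D^4)_{\delta g_P+g_\circ}\lra\Riem^+(P\times K).\qedhere
\]
\end{proof}

\begin{thebibliography}{BERW17}

\bibitem[AFH26]{AFH} G.~Antonelli, G.~Frenck and B.~Hanke, \emph{Spaces of metrics with positive spectral scalar curvature}, arXiv:2607.28467.

\bibitem[AF20]{AF} D.~Ayala and J.~Francis, \emph{A factorization homology primer}, Handbook of Homotopy Theory, CRC Press, 2020.

\bibitem[BK19]{BK} R.~Bamler and B.~Kleiner, \emph{Ricci flow and contractibility of spaces of metrics}, arXiv:1909.08710.

\bibitem[BERW17]{BERW} B.~Botvinnik, J.~Ebert and O.~Randal-Williams, \emph{Infinite loop spaces and positive scalar curvature}, Invent. Math. \textbf{209} (2017).

\bibitem[Che04]{Chernysh} V.~Chernysh, \emph{On the homotopy type of the space $\mathcal{R}^+(M)$}, arXiv:math/0405235.

\bibitem[EF21]{EF} J.~Ebert and G.~Frenck, \emph{The Gromov--Lawson--Chernysh surgery theorem}, Bol. Soc. Mat. Mex. \textbf{27} (2021); arXiv:1807.06311.

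\bibitem[ERW19]{ERW2} J.~Ebert and O.~Randal-Williams, \emph{Infinite loop spaces and positive scalar curvature in the presence of a fundamental group}, Geom. Topol. \textbf{23} (2019); arXiv:1711.11363.

\bibitem[ERW22]{ERW3} J.~Ebert and O.~Randal-Williams, \emph{The positive scalar curvature cobordism category}, Duke Math. J. \textbf{171} (2022); arXiv:1904.12951.

\bibitem[EW20]{EW} J.~Ebert and M.~Wiemeler, \emph{On the homotopy type of the space of metrics of positive scalar curvature}, arXiv:2012.00432.

\bibitem[Fre21]{Frenck} G.~Frenck, \emph{$H$-space structures on spaces of metrics of positive scalar curvature}, Trans. Amer. Math. Soc. \textbf{374} (2021); arXiv:2004.01033.

\bibitem[GRW14]{GRW} S.~Galatius and O.~Randal-Williams, \emph{Stable moduli spaces of high-dimensional manifolds}, Acta Math. \textbf{212} (2014).

\bibitem[KPT26]{KPT} S.~Kang, J.~Park and M.~Taniguchi, \emph{Exotic diffeomorphisms and psc metrics on the $4$-sphere}, arXiv:2611.37808.

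\bibitem[Kor24]{Kordass} J.-B.~Korda\ss, \emph{On the space of Riemannian metrics satisfying surgery stable curvature conditions}, Math. Ann. \textbf{388} (2024).

\bibitem[Lur09]{HTT} J.~Lurie, \emph{Higher Topos Theory}, Ann. of Math. Stud. 170, Princeton University Press, 2009.

\bibitem[Lur17]{HA} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem[RS01]{RS} J.~Rosenberg and S.~Stolz, \emph{Metrics of positive scalar curvature and connections with surgery}, Surveys on Surgery Theory, Vol.~2, Princeton University Press, 2001.

\bibitem[Rub01]{Rub} D.~Ruberman, \emph{Positive scalar curvature, diffeomorphisms and the Seiberg--Witten invariants}, Geom. Topol. \textbf{5} (2001).

\bibitem[SP18]{SP} C.~Schommer-Pries, \emph{Tori detect invertibility of topological field theories}, Geom. Topol. \textbf{22} (2018).

\bibitem[Til97]{Till} U.~Tillmann, \emph{On the homotopy of the stable mapping class group}, Invent. Math. \textbf{130} (1997).

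\bibitem[Wal64]{Wall4} C.~T.~C.~Wall, \emph{On simply-connected $4$-manifolds}, J. London Math. Soc. \textbf{39} (1964).

\bibitem[Wal65]{WallFin} C.~T.~C.~Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. \textbf{81} (1965).

\bibitem[Wal14]{Walsh} M.~Walsh, \emph{$H$-spaces, loop spaces and the space of positive scalar curvature metrics on the sphere}, Geom. Topol. \textbf{18} (2014); arXiv:1301.5670.

\bibitem[Wie16]{Wie} M.~Wiemeler, \emph{Circle actions and scalar curvature}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\end{thebibliography}

\end{document}
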